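# Analytic quasi-periodic cocycles without a gap: sharp uniform estimates and continuity at all frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duarte and Klein proved a uniform large deviation theorem for possibly singular analytic cocycles over a translation of $\mathbb T^d$. They assumed a Diophantine frequency and a simple top Lyapunov exponent. We remove both assumptions. For Diophantine exponent $\tau$ we obtain the optimal deviation scale $n^{-1/\tau}$ and the optimal general modulus of continuity $|\log\delta|^{-1/(\tau-1)}$. We prove that all Lyapunov exponents, in every matrix and torus dimension, are continuous in the cocycle at every frequency, and jointly continuous at every rationally independent frequency. We also show that for $d\ge2$ the weak-Hölder theorem of Duarte and Klein cannot be improved to Hölder continuity.

## 1. Introduction

### 1.1 Setting

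Write $|\cdot|$ for the sup norm on $\mathbb R^d$ and the induced distance on $\mathbb T^d$. Write $\|t\|_{\mathbb T}=\operatorname{dist}(t,\mathbb Z)$ and $t^+=\max\{t,0\}$, and let $\operatorname{mes}$ be Haar measure.

Let $\mathbb T^d_r=\{z\in\mathbb C^d/\mathbb Z^d:|\operatorname{Im}z|<r\}$. Let $\mathcal A$ be the Banach space of bounded holomorphic maps $A:\mathbb T_r^d\to\mathrm{Mat}_m(\mathbb C)$, with norm $\|A\|_r=\sup_z\|A(z)\|$. No invertibility is assumed. For $\omega\in\mathbb T^d$ put $A_0=I$ and
$$A_n(z)=A(z+(n-1)\omega)\cdots A(z),\qquad L^{(n)}=\frac1n\int_{\mathbb T^d}\log\|A_n\|,\qquad L(A,\omega)=\lim_nL^{(n)}=\inf_nL^{(n)}.$$
The Lyapunov exponents $L=L_1\ge\dots\ge L_m\ge-\infty$ satisfy
$$\Lambda_p:=L_1+\dots+L_p=L(\wedge^pA,\omega).$$
We set $L_{m+1}=-\infty$. We call $\omega$ *rationally independent* if $k\cdot\omega\notin\mathbb Z$ for all $k\in\mathbb Z^d\setminus\{0\}$.

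For $0<\gamma\le1$, $\tau>1$ and $3\le K\le\infty$, let
$$\mathrm{DC}(\gamma,\tau,K)=\{\omega:\ \|k\cdot\omega\|_{\mathbb T}\ge\gamma|k|^{-\tau}\text{ for all }k\in\mathbb Z^d,\ 0<|k|\le K\}.$$
For $K=\infty$ this is the usual Diophantine condition. For each finite $K$, every rationally independent $\omega$ is an interior point of $\mathrm{DC}(\gamma,2,K)$ for some $\gamma$.

### 1.2 The best previous results

Large deviation estimates for such cocycles originate with Bourgain–Goldstein [BG] and Goldstein–Schlag [GS]. The main theorem of Duarte and Klein [DK] treats real cocycles with $\omega\in\mathrm{DC}(\gamma,d+1,\infty)$ and $L_1(A)>L_2(A)$. It gives unspecified $a,b>0$ such that, for all $B$ near $A$ and all large $n$,
$$\operatorname{mes}\{x:|\tfrac1n\log\|B_n(x)\|-L^{(n)}(B)|>n^{-a}\}<e^{-n^b}.\tag{1.1}$$
They deduce that, at this fixed frequency, all $L_p$ are continuous, and that $\Lambda_p$ is weak-Hölder where $L_p>L_{p+1}$.

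To my knowledge, the strongest results beyond a fixed Diophantine frequency are the following.

* For $d=1$ and all $m$, Avila, Jitomirskaya and Sadel [AJS] proved joint continuity in $(A,\omega)$ at irrational $\omega$, extending Bourgain–Jitomirskaya [BJ]. Their method uses dominated splittings, to which there are topological obstructions for $d>1$ [DK2].
* For all $d$, Bourgain [B2] treated Schrödinger cocycles. Powell [P1] extended this to $m=2$ with $\det A\not\equiv0$. He proved continuity in $A$ at every $\omega$, and joint continuity at rationally independent $\omega$. He also proved a large deviation estimate, with unspecified exponents, under a finite-range Diophantine condition.
* For $m=2$, $\det A\not\equiv0$, $L_1>L_2$ and Diophantine $\omega$, Powell [P2] proved a pointwise joint weak-Hölder estimate.

### 1.3 New results

Put
$$\varepsilon_n=(\gamma n)^{-1/\tau}+\frac{\log K}{K},$$
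where the last term is $0$ if $K=\infty$.

**Theorem 1 (uniform large deviations).** Let $R\ge1$. There are $C,c>0$, depending only on $d,m,r,\tau,R$, such that the following hold for all $\|A\|_r\le1$, all $\omega\in\mathrm{DC}(\gamma,\tau,K)$ and all $n\ge1$.

(a) For every $x\in\mathbb T^d$,
$$\tfrac1n\log\|A_n(x)\|\le\max\{L,-R\}+C\varepsilon_n.$$

(b) If $L\ge-R$, then $0\le L^{(n)}-L\le C\varepsilon_n$, and for all $t>0$,
$$\operatorname{mes}\{x:|\tfrac1n\log\|A_n(x)\|-L|>t\}\le Ce^{-ct/\varepsilon_n}.$$

**Theorem 2 (continuity).** Each $L_p:\mathcal A\times\mathbb T^d\to[-\infty,\infty)$ is jointly continuous at every $(A,\omega)$ with $\omega$ rationally independent. For every fixed $\omega\in\mathbb T^d$, it is continuous in $A$.

Joint continuity is well known to fail at all other frequencies. Indeed, for $A=\operatorname{diag}(e^{\cos2\pi k\cdot x},1)$ with $k\ne0$, one has $L=1/\pi$ if $k\cdot\omega\in\mathbb Z$, and $L=0$ otherwise.

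The condition $\|A\|_r\le1$ is only a scalar normalization. By Theorem 2, Theorem 1(b) therefore applies uniformly near every cocycle with $L>-\infty$. For the frequencies of [DK], **estimate (1.1) holds without the gap hypothesis, for all $a,b>0$ with $a+b<1/(d+1)$.**

**Theorem 3 (moduli of continuity).** Let $\omega\in\mathrm{DC}(\gamma,\tau,\infty)$ and $\Lambda_p(A,\omega)>-\infty$. There are $C,c,\delta_0>0$ with the following property. Let $B,B'\in\mathcal A$ and $\omega'\in\mathbb T^d$ satisfy
$$\|B-A\|_r<\delta_0,\qquad 0<\delta:=\|B-B'\|_r+|\omega-\omega'|<\delta_0.$$

(a) We have $|\Lambda_p(B,\omega)-\Lambda_p(B',\omega')|\le C|\log\delta|^{-1/(\tau-1)}$.

(b) If $L_p(A,\omega)>L_{p+1}(A,\omega)$, this bound improves to $C\exp(-c|\log\delta|^{1/\tau})$.

**Theorem 4 (sharpness).** There are real $2\times2$ cocycles $A^\delta\in\mathcal A$, with $\|A^\delta-A^0\|_r=\delta$, of each of the following kinds.

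(a) For any $d\ge1$ and $\tau>d$, and for suitable $\gamma$ and $\omega\in\mathrm{DC}(\gamma,\tau,\infty)$,
$$L^{(n)}(A^0)-L(A^0)\ge cn^{-1/\tau},\qquad L(A^\delta)-L(A^0)\ge c|\log\delta|^{-1/(\tau-1)}$$
along sequences $n\to\infty$ and $\delta\to0$.

(b) For any $d\ge2$ and any rationally independent $\omega$, we have $L_1(A^0)=1$ and $L_2(A^0)=0$, but
$$\lim_{\delta\downarrow0}\delta^{-\alpha}\big(L(A^\delta)-L(A^0)\big)=\infty\quad\text{for every }\alpha>0.$$

Thus the scale $n^{-1/\tau}$ in Theorem 1 and the modulus in Theorem 3(a) are optimal. I do not claim that the exponent in Theorem 3(b) is optimal. For $d=1$ with a gap, Hölder estimates are known in many cases, starting with [GS]. The determinant of $A^0$ in Theorem 4(b) has zeros, so that example does not decide Hölder continuity for multi-frequency Schrödinger cocycles.

### 1.4 Method

Theorems 1 and 2 do not use the avalanche principle. We replace it by the convexity in $n$ of $\int\log\det(I+e^{2s}A_n^*A_n)$, together with a discrete maximum principle. Neither requires a gap or invertibility.

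Several other ideas have precedents. Orbit density is combined with subharmonicity in [AJS, §2]. Truncation from below is used in [DK]. The separation of very small and moderately large divisors in Section 5 is inspired by [B2].

In Sections 2–6, constants $C,c$ depend only on $d,m,r,\tau,R$. In particular, **they do not depend on $\gamma$ or $K$**. "Dyadic" means a power of $2$. Unlabelled integrals and maxima of functions are over $\mathbb T^d$.

## 2. A substitute for the avalanche principle

For an $m\times m$ matrix $g$ with singular values $\sigma_1\ge\dots\ge\sigma_m$, and for $s\in\mathbb R$, define
$$\phi_s(g)=\tfrac12\log\det(I+e^{2s}g^*g)=\tfrac12\sum_i\log(1+e^{2s}\sigma_i^2),$$
$$\psi_s(g)=\sum_i(s+\log\sigma_i)^+=\max_{0\le p\le m}\big(ps+\log\|\wedge^pg\|\big),$$
where $\wedge^0g=1$. Then
$$0\le\psi_s\le\phi_s\le\psi_s+m,\qquad0\le\partial_s\phi_s\le m,\qquad\phi_s(e^tg)=\phi_{s+t}(g).\tag{2.1}$$
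If $g$ is a contraction, meaning $\|g\|\le1$, then $\phi_s(g)\le m(s^++1)$. The function $\phi_s$ is continuous and plurisubharmonic, because
$$\det(I+e^{2s}g^*g)=\sum_pe^{2ps}\|\wedge^pg\|_{\rm HS}^2.$$

The next inequality is a form of the classical strong subadditivity of $\log\det$. It is an analogue of Frobenius' rank inequality.

**Lemma 2.1.** If $X,Y$ are contractions, then $\phi_s(XgY)\le\phi_s(g)$ and
$$\phi_s(XgY)+\phi_s(g)\ge\phi_s(Xg)+\phi_s(gY).$$

*Proof.* The first claim follows from $\sigma_i(XgY)\le\sigma_i(g)$.

For the second, absorb $e^s$ into $g$ and assume, by continuity, that $X$ is invertible. Put $W=(X^*X)^{-1}-I\ge0$. Since $I+Xgg^*X^*=X(I+W+gg^*)X^*$,
$$2\phi_0(Xg)-2\phi_0(g)=\log\det(X^*X)+\log\det\big(I+W^{1/2}(I+gg^*)^{-1}W^{1/2}\big).$$
Replacing $g$ by $gY$ replaces $gg^*$ by $gYY^*g^*\le gg^*$. This can only increase the right side. ∎

Let $G$ be a continuous contraction-valued cocycle on $\mathbb T^d$ over a translation by $\theta$. Lemma 2.1, with $g=G_{n-1}(x+\theta)$, gives
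$$\phi_s(G_{n+1}(x))+\phi_s(G_{n-1}(x+\theta))\ge\phi_s(G_n(x))+\phi_s(G_n(x+\theta)).\tag{2.2}$$
So $\Phi(n)=\int\phi_s(G_n)$ is nonnegative, nonincreasing and **convex** in $n\ge0$. In particular,
$$0\le\Phi(n-1)-\Phi(n)\le\frac{\Phi(0)}n\le\frac{m(s^++1)}n.\tag{2.3}$$

**Lemma 2.2 (maximum principle).** Let $T\ge2$ be an integer, $\ell\ge0$ and $\eta>0$. For integers $0\le p\le m$ and $0\le t\le T$, let $a_p(t)\in[-\infty,0]$, with $a_0\equiv0$ and $a_p(T)\le-pT\ell$. Put $P(s,t)=\max_p(ps+a_p(t))$. Suppose that
$$P(s,t-1)-2P(s,t)+P(s,t+1)\ge-\eta\qquad(0\le s\le T\ell,\ 0<t<T).\tag{2.4}$$
Then $a_1(t)\le-t\ell+2m\ell+\eta T^2$ for all $t$.

*Proof.* For $s<0$ we have $P=0$, so (2.4) holds for all $s\le T\ell$. It suffices to show that
$$\Psi(p,t)=a_p(t)+pt\ell-p(2m-p)\ell-\eta t(T-t)$$
is nonpositive, and then take $p=1$.

Suppose that $\Psi$ has a positive maximum $\Psi^*$ at $(p,t)$. Then $0<t<T$. Put $s=(t-2m+2p)\ell\le T\ell$. For all $(q,t')$,
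$$qs+a_q(t')=\Psi(q,t')+\eta t'(T-t')+\ell\big[q(t-t')+p^2-(q-p)^2\big].$$
If $|t-t'|\le1$, the bracket is maximal at $q=p$, because $(q-p)(t-t')\le(q-p)^2$ for integers $q$. Hence for $t'\in\{t-1,t,t+1\}$,
$$P(s,t')\le\Psi^*+\eta t'(T-t')+\ell\big[p(t-t')+p^2\big],$$
with equality at $t'=t$. The left side of (2.4) is therefore at most $-2\eta$, a contradiction. ∎

## 3. Analytic tools

We use two standard facts.

First, if $u$ is plurisubharmonic on $\mathbb T^d_r$, with $u\le V$ there and $u\le V_0$ on $\mathbb T^d$, then
$$u(z)\le V_0+(V-V_0)|\operatorname{Im}z|/r.\tag{3.1}$$
This is the three-lines theorem applied to $\zeta\mapsto u(x+\zeta y/|y|)$, where $z=x+iy$.

Second, a $1$-periodic subharmonic function with $|u|\le V$ on $|\operatorname{Im}z|<r$ satisfies $|\hat u(k)|\le C_rV/|k|$ for $k\ne0$ [B1, Chapter 4]. Apply this in each variable separately and use Parseval's identity. For continuous plurisubharmonic $u$ with $|u|\le V$ on $\mathbb T^d_r$, we get
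$$\sum_{|k|>Q}|\hat u(k)|^2\le CV^2/Q\qquad(Q\ge1).\tag{3.2}$$

The next two lemmas are versions of Cartan's estimate (compare [Br]) and of the classical transference principle. A set is *$\rho$-dense* if every point of $\mathbb T^d$ is within distance $\rho$ of one of its points. Any single point is $1$-dense.

**Lemma 3.1.** Let $0<\rho\le1$ and $a>0$. Let $v\le0$ be plurisubharmonic on $\mathbb T^d_{\rho r}$, with $v\ge-a$ on a $\rho$-dense subset $Z$ of $\mathbb T^d$. Then
$$\int e^{c|v|/a}\le C,\qquad\int|v|\le C_0a,$$
where $c$, $C$ and $C_0>1$ depend only on $d,r$.

*Proof.* First let $w\le0$ be subharmonic on $|\operatorname{Im}\zeta|<r/2$, with $w(0)\ge-1$. We claim that $\int_0^1e^{c|w(t)|}dt\le C$.

Transfer $w$ to the unit disc by the conformal map $\tanh(\pi\zeta/2r)$. It sends $[0,1]$ to some $[0,b]$, $b<1$, in a bi-Lipschitz way. Fix $b<b'<1$. The Riesz representation gives
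$$-w=w_0+\int_{|\xi|\le b'}\mathcal G(\cdot,\xi)\,d\nu(\xi),$$
where $\mathcal G$ is the Green function of the disc, $\nu\ge0$, and $w_0\ge0$ is harmonic on $|\zeta|<b'$.

Evaluation at $0$ gives $w_0(0)\le1$ and $\nu\{|\xi|\le b'\}\le1/\log(1/b')$. Harnack's inequality bounds $w_0$ on $[0,b]$. Also $0\le\mathcal G(t,\xi)\le\log(2/|t-\xi|)$. For $c=\frac12\log(1/b')$, Jensen's inequality therefore bounds $e^{c|w(t)|}$ by a constant times an average of the functions $|t-\xi|^{-1/2}$. This proves the claim.

Now let $x_0\in Z$. Apply the claim to $w(\zeta)=v(x_0+2\rho\zeta\theta)/a$ for each $\theta\in\mathbb R^d$ with $|\theta|=1$. Polar coordinates give
$$\int_{x_0+[-2\rho,2\rho]^d}e^{c|v|/a}\le C\rho^d.$$
At most $C\rho^{-d}$ such cubes suffice to cover the torus. This gives the first estimate, which implies the second. ∎

Put $\beta=1/\tau\in(0,1)$ and $\rho_n=(\gamma n)^{-\beta}+1/K$. Then
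$$n\rho_n\ge1,\qquad\rho_n\le\varepsilon_n,\qquad\rho_{n'}\le\rho_n\le(n'/n)^\beta\rho_{n'}\quad(n\le n').\tag{3.3}$$

**Lemma 3.2.** If $\omega\in\mathrm{DC}(\gamma,\tau,K)$, then $\{j\omega:0\le j\le n\}$ is $\tilde\rho_n$-dense, where $\tilde\rho_n=\min\{1,C\rho_n\}$.

*Proof.* Fix a nonzero real Schwartz function $\chi$ on $\mathbb R^{d+1}$ whose Fourier transform is supported in $\{|\xi|\le1/3\}$. Fix $D=D(d)\ge1$ so large that
$$F(w)=\Big(D^2-\sum_iw_i^2\Big)\chi(w)^2$$
has positive integral. Then $\hat F$ is supported in $\{|\xi|\le2/3\}$.

Let $Q=\min\{K,(\gamma n/2D)^\beta\}$, so that $1/Q\le2D\rho_n$. If $Q<1$ the claim is trivial. Otherwise $\alpha=\gamma Q^{-\tau}$ lies in $[2D/n,1]$. Consider the lattice and its dual,
$$\Gamma=\{(\alpha j,Q(j\omega-l)):j\in\mathbb Z,\ l\in\mathbb Z^d\},\qquad\Gamma^*=\Big\{\Big(\frac{i-k\cdot\omega}\alpha,\frac kQ\Big):i\in\mathbb Z,\ k\in\mathbb Z^d\Big\}.$$
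Every nonzero vector of $\Gamma^*$ has norm at least $1$. By Poisson summation, $\sum_{w\in\Gamma}F(w-w_0)>0$ for every $w_0$. So some $w\in\Gamma$ satisfies $|w-w_0|<D$.

Taking $w_0=(D,Qx)$ gives $0<j<n$ with $|j\omega-l-x|<D/Q\le2D^2\rho_n$. ∎

## 4. Comparing consecutive dyadic scales

In Sections 4 and 5 we assume $\|A\|_r\le1$. Put
$$u_n=\max\{-R,\tfrac1n\log\|A_n\|\},\qquad\mu_n=\max u_n,\qquad\lambda_n=\int u_n,\qquad f_{s,n}=\phi_s(A_n).$$
Then $\max\{-R,L^{(n)}\}\le\lambda_n\le\mu_n\le0$. Submultiplicativity gives $\mu_{2n}\le\mu_n$ and $\lambda_{2n}\le\lambda_n$.

In this section $\omega\in\mathrm{DC}(\gamma,\tau,K)$.

**Lemma 4.1.** Let $h,q\ge1$ be integers, $n=qh\le N$, $s\le RN$ and $E\ge0$. Suppose that $\|A_l(x)\|\le e^{l\mu_h+E}$ for all $0\le l\le h$ and $x\in\mathbb T^d$. Then
$$\max f_{s,n}-\int f_{s,n}\le C\Big(E+N\rho_h+\frac{(s+n\mu_h)^+}q\Big).$$

*Proof.* Put $s_0=s+n\mu_h$, $\rho=\tilde\rho_h$ and $V=m(RN+1)$. For $0\le i\le q$ let
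$$F_i=\phi_{s_0}(e^{-ih\mu_h}A_{ih})=f_{s+(n-ih)\mu_h,\;ih}.$$
These functions are plurisubharmonic on $\mathbb T^d_r$ and take values in $[0,V]$. Write $F_i^*=\max F_i$, $\bar F_i=\int F_i$ and $D_i=F_i^*-\bar F_i$. We have $D_0=0$, and we must bound $D_q$.

The cocycle $e^{-h\mu_h}A_h$ is contraction-valued on the real torus. So (2.3) gives
$$\bar F_{i-1}-\bar F_i\le m(s_0^++1)/i.$$

For $0\le j\le h$, the matrix $e^{-ih\mu_h}A_{ih}(x)$ is obtained from $e^{-(i-1)h\mu_h}A_{(i-1)h}(x+j\omega)$ by multiplying on each side by a matrix of norm at most $e^E$. By Lemma 2.1 and (2.1),
$$F_{i-1}(x+j\omega)\ge F_i(x)-2mE.$$
Choose $x$ maximizing $F_i$. By Lemma 3.2, $F_{i-1}\ge F_i^*-2mE$ on a $\rho$-dense set.

By (3.1), $v=F_{i-1}-F_{i-1}^*-V\rho$ is nonpositive on $\mathbb T^d_{\rho r}$. Lemma 3.1 therefore gives
$$D_{i-1}\le\int|v|\le C_0\big(F_{i-1}^*-F_i^*+2mE+V\rho\big).$$
With $\vartheta=1-1/C_0\in(0,1)$, this rearranges to
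$$D_i\le\vartheta D_{i-1}+2mE+V\rho+m(s_0^++1)/i.$$
Since $q/i\le1+q-i$ for $1\le i\le q$, we have $\sum_{i=1}^q\vartheta^{q-i}/i\le C/q$. Iterating, and using $N\rho_h\ge1$, proves the lemma. ∎

**Proposition 4.2.** For dyadic $N\ge2$, we have $\mu_{N/2}-\mu_N\le C\rho_N$. Moreover, for dyadic $h$,
$$\log\|A_l(x)\|\le l\mu_h+Ch\rho_h\qquad(0\le l\le h,\ x\in\mathbb T^d).\tag{4.1}$$

*Proof.* Let $S=S_N$ be the maximum of $(\mu_{n/2}-\mu_n)/\rho_n$ over dyadic $2\le n\le N$. For dyadic $n\le n'\le N$,
$$0\le\mu_n-\mu_{n'}\le S\rho_n\log_2(n'/n).\tag{4.2}$$
Let $h\le N$ be dyadic and $0\le l\le h$. The binary expansion of $l$, with (3.3) and (4.2), gives
$$\log\|A_l(x)\|-l\mu_h\le\sum_{\text{dyadic }n\le h}n(\mu_n-\mu_h)\le Sh\rho_h\sum_{i\ge0}i\,2^{-i(1-\beta)}\le CSh\rho_h.\tag{4.3}$$
Both assertions will thus follow once we show that $S_N\le C$.

Let $2\le T\le M$ be dyadic constants, to be chosen below. Suppose $N\ge M$, and put
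$$H=N/T,\qquad h=N/M,\qquad\ell=H(\mu_H-\mu_N).$$
The cocycle $G=e^{-H\mu_H}A_H$ over $H\omega$ is contraction-valued on $\mathbb T^d$. We apply Lemma 2.2 to
$$a_p(t)=\max_x\log\|\wedge^pG_t(x)\|.$$
These numbers are nonpositive, and $a_p(T)\le pN(\mu_N-\mu_H)=-pT\ell$. Also $P(s,t)=\max_x\psi_s(G_t(x))$.

To verify (2.4), let $0\le s\le T\ell$ and $0<t<T$. Then $\phi_s(G_t)=f_{s',n}$, where $n=tH$ and $s'=s-n\mu_H$. We have
$$s'\le-N\mu_N\le RN,\qquad s'+n\mu_h\le N(\mu_h-\mu_N)\le NS\rho_h\log_2M,\qquad n/h\ge M/T.$$
Apply Lemma 4.1 with $E=CSh\rho_h$, as allowed by (4.3). It gives
$$\max\phi_s(G_t)-\int\phi_s(G_t)\le CN\rho_h\Big(1+\frac{ST\log_2M}M\Big).$$
The sequence $\int\phi_s(G_t)$ is convex in $t$. By (2.1),
$$\int\phi_s(G_t)-m\le P(s,t)\le\max\phi_s(G_t)\qquad(0\le t\le T).$$
Hence (2.4) holds with $\eta=CN\rho_h(1+STM^{-1}\log_2M)$.

Use Lemma 2.2 at $t=T/2$ and divide by $N/2$. Since also $-R\le\mu_N$, we obtain
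$$\mu_{N/2}-\mu_N\le\frac{4m}T(\mu_H-\mu_N)+\frac{2\eta T^2}N.$$
By (4.2) and (3.3),
$$\frac{\mu_{N/2}-\mu_N}{\rho_N}\le\big(4mT^{\beta-1}\log_2T+CT^3M^{\beta-1}\log_2M\big)S_N+CT^2M,$$
where $C$ does not depend on $T$ or $M$. As $\beta<1$, we can fix first $T$ and then $M$ so that the coefficient of $S_N$ is at most $1/2$.

For $N<M$, the ratio on the left is at most $RM$ by (3.3). Since $S_N$ is finite and nondecreasing in $N$, it follows that $S_N\le S_N/2+C$. ∎

**Lemma 4.3.** Let $n\ge1$, $\mu\in[-R,0]$ and $E\ge0$. Suppose that $\|A_l(x)\|\le e^{l\mu+E}$ for all $0\le l\le n$ and $x\in\mathbb T^d$. Suppose also that $\|A_{2n}(x_0)\|\ge e^{2n\mu}$ for some $x_0\in\mathbb T^d$. Then
$$\int\exp\Big(c\,\frac{\big|\log\|A_n\|-n\mu\big|}{E+n\rho_n}\Big)\le C.$$

*Proof.* For $0\le j\le n$, split $A_{2n}(x_0)$ into blocks of lengths $j$, $n$ and $n-j$. This gives
$$\log\|A_n(x_0+j\omega)\|\ge n\mu-2E.$$
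Put $\rho=\tilde\rho_n$. By (3.1) with $V=0$, the function $v=\log\|A_n\|-n\mu-E-Rn\rho$ is nonpositive on $\mathbb T^d_{\rho r}$. Apply Lemmas 3.2 and 3.1 with $a=3E+Rn\rho$. ∎

**Corollary 4.4.** For dyadic $n$,
$$\mu_n\le\max\{-R,L^{(n)}\}+C\rho_n\le\lambda_n+C\rho_n,\qquad\lambda_n-\lambda_{2n}\le C\rho_n.\tag{4.4}$$

*Proof.* By Proposition 4.2, $\mu_n\le\mu_{2n}+C\rho_n$. This gives the first estimate if $\mu_{2n}=-R$.

Otherwise Lemma 4.3 applies with $\mu=\mu_{2n}$ and $E=Cn\rho_n$, by (4.1) with $h=2n$. It gives $|L^{(n)}-\mu_{2n}|\le C\rho_n$, and the first estimate follows again.

Finally, $\lambda_n\le\mu_n\le\mu_{2n}+C\rho_n\le\lambda_{2n}+C'\rho_n$. ∎

## 5. Few scales contribute, whatever the frequency

For finite $K$, the bounds $\rho_{2^j}$ are not summable. The next proposition overcomes this. Fix **any** $\omega\in\mathbb T^d$, and put
$$\Delta_j=\sup_{\|A\|_r\le1}(\lambda_{2^j}-\lambda_{2^{j+1}})\in[0,R].$$

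**Proposition 5.1.** For every $t>0$, we have $\#\{j\ge0:\Delta_j>t\}\le C\log(2+1/t)$.

*Proof.* Let $T\ge2$ be dyadic. It suffices to show that $\Delta_j\le C/T$ for all but $C\log T$ values of $j$.

Put $Q=T^{14}$. Call a dyadic number $h$ *resonant* if
$$Q^{-d}\le h\|k\cdot\omega\|_{\mathbb T}\le Q^d\quad\text{for some }|k|\le Q.$$

*Step 1: there are at most $C\log T$ resonant numbers.* Let $\mathcal V$ be the set of nonzero values of $\|k\cdot\omega\|_{\mathbb T}$ with $|k|\le Q$. Let $U=(d+1)!\,Q^d$. We claim that there are no $v_0,\dots,v_d\in\mathcal V$ with $v_0<1/U$ and $v_{i+1}<v_i/U$.

Suppose there were. Write $v_i=|\theta_i|$, where $\theta_i\equiv k_i\cdot\omega\pmod1$ and $|k_i|\le Q$. Cramer's rule gives a nontrivial integer relation $\sum c_ik_i=0$ with $|c_i|\le d!\,Q^d$. The integer $\sum c_i\theta_i$ has modulus less than $1$, so it vanishes. If $i$ is the first index with $c_i\ne0$, then
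$$v_i\le\sum_{l>i}|c_l|v_l<v_i,$$
which is impossible.

Selecting elements of $\mathcal V$ greedily in decreasing order, we see that $\mathcal V$ is covered by $[1/U,1]$ and at most $d$ intervals $[v/U,v]$. The resonant numbers thus lie in $d+1$ intervals, each with endpoint ratio $UQ^{2d}$. This proves Step 1.

From now on let $N=2^{j+1}\ge T^3$, and suppose that $h=N/T$ is not resonant. This excludes at most $C\log T$ values of $j$, and the excluded values do not depend on $A$.

*Step 2: almost invariance under $h\omega$.* Let $0\le s\le RN$ and $1\le t\le T$. Put
$$f=f_{s,th},\qquad g_{s,t}=f(\cdot+h\omega)-f.$$
Then $0\le f\le CN$ on $\mathbb T_r^d$. Both $f$ and $f(\cdot+\omega)$ dominate $f_{s,th+1}$. Hence (2.3) gives
$$\|f(\cdot+\omega)-f\|_{L^1}\le2\int(f_{s,th}-f_{s,th+1})\le CN/h.$$
So $|\hat f(k)|\le CN$ and $|\hat f(k)|\,\|k\cdot\omega\|_{\mathbb T}\le CN/h$. As $h$ is not resonant, for $|k|\le Q$ we get
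$$|\hat g_{s,t}(k)|\le CN\min\Big\{h\|k\cdot\omega\|_{\mathbb T},\ \frac1{h\|k\cdot\omega\|_{\mathbb T}}\Big\}\le CNQ^{-d}.$$
Together with (3.2), this gives $\|g_{s,t}\|_{L^2}\le CNQ^{-1/2}=CNT^{-7}$.

Let $W(x)=\max_{s,t}|g_{s,t}(x)|$, with $s,t$ in the ranges above. The function $g_{s,t}$ is $2m$-Lipschitz in $s$. Using $T^3+1$ equally spaced values of $s$, we obtain
$$\int W\le CNT^{-3}+CT^4\cdot NT^{-7}\le CNT^{-3}.\tag{5.1}$$

*Step 3: the maximum principle at each point.* Fix $x$, and put
$$a_p(t)=\log\|\wedge^pA_{th}(x)\|,\qquad\ell=-hu_N(x)\in[0,Rh].$$
Then $a_p(t)\le0$, $a_p(T)\le-pT\ell$ and $T\ell\le RN$. Apply (2.2) with $G=A_h$, and set $g_{s,0}=0$. For $0\le s\le RN$ and $0<t<T$, this gives
$$f_{s,(t+1)h}(x)-2f_{s,th}(x)+f_{s,(t-1)h}(x)\ge g_{s,t}(x)-g_{s,t-1}(x)\ge-2W(x).$$
By (2.1), condition (2.4) holds with $\eta=2W(x)+2m$. Lemma 2.2 at $t=T/2$ yields
$$u_{N/2}(x)\le u_N(x)+\frac{4mR}T+\frac{4T^2(W(x)+m)}N.$$
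Integrate, and use (5.1) and $N\ge T^3$. The result is $\lambda_{N/2}-\lambda_N\le C/T$. ∎

For every $\kappa>0$, it follows that
$$\sum_j\min\{\Delta_j,\kappa\}=\int_0^\kappa\#\{j:\Delta_j>t\}\,dt\le C\kappa\log(2+1/\kappa).\tag{5.2}$$
Taking $\kappa=R$ shows that $\sum_j\Delta_j<\infty$.

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Let $\lambda_\infty=\lim_j\lambda_{2^j}$. By (4.4),
$$\lambda_\infty\le\max\{L,-R\}+C/K,\qquad\lambda_{2^j}-\lambda_{2^{j+1}}\le C(\gamma2^j)^{-\beta}+\min\{\Delta_j,C/K\}.$$
Summing, with (5.2), gives $\lambda_n-\lambda_\infty\le C\varepsilon_n$ for dyadic $n$. Using (4.4) again,
$$\mu_n\le\max\{L,-R\}+C\varepsilon_n\qquad(n\text{ dyadic}).$$
For general $n$, split $A_n$ according to the binary expansion of $n$, and use $\sum_{2^j\le n}2^j\varepsilon_{2^j}\le Cn\varepsilon_n$. This proves (a).

Now suppose $L\ge-R$. Integrating (a) gives the bound on $L^{(n)}-L$. The sequence $l\varepsilon_l$ is increasing, and
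$$\max\log\|A_{2n}\|\ge2nL^{(2n)}\ge2nL.$$
So Lemma 4.3 applies with $\mu=L$ and $E=Cn\varepsilon_n$. Markov's inequality gives (b). ∎

### Proof of Theorem 2

It suffices to treat $L$. Exterior powers then give the result for every $\Lambda_p$. Where $\Lambda_p$ is finite we use $L_p=\Lambda_p-\Lambda_{p-1}$, and elsewhere we use $L_p\le\Lambda_p/p$.

By Fatou's lemma, $L=\inf L^{(n)}$ is jointly upper semicontinuous. We may therefore assume $L(A,\omega)>-\infty$. After scaling, $\|A\|_r<1$. Choose $R_0\ge1$ with $L(A,\omega)>-R_0$.

*Joint continuity.* Let $\omega$ be rationally independent. Fix $K<\infty$, and choose $\gamma$ so that $\mathrm{DC}(\gamma,2,K)$ is a neighbourhood of $\omega$. For fixed $n$, the quantity $\max_x\|B_n(x)\|$ is continuous in $(B,\omega')$. At $(A,\omega)$ it is at least $e^{nL(A,\omega)}$. Hence Theorem 1(a) gives
$$\liminf_{(B,\omega')\to(A,\omega)}\max\{L(B,\omega'),-R_0\}\ge L(A,\omega)-C\Big((\gamma n)^{-1/2}+\frac{\log K}K\Big).$$
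The constant $C$ is independent of $\gamma$ and $K$. Let $n\to\infty$, and then $K\to\infty$. Since $L(A,\omega)>-R_0$, lower semicontinuity follows.

*Fixed arbitrary $\omega$.* Write $\lambda_n^R$ to show the truncation level. Each $\lambda_n^R$ is continuous on the unit ball of $\mathcal A$. Since $\sum\Delta_j<\infty$, the dyadic limit $\lambda^R_\infty$ is uniform on the ball, and hence continuous.

In particular, $\lambda_\infty^{R_0}(B)>-R_0$ for all $B$ in a neighbourhood of $A$. For such $B$ and dyadic $n$, the nonpositive function $v=\frac1n\log\|B_n\|$ exceeds $-R_0$ somewhere on $\mathbb T^d$. Lemma 3.1 with $\rho=1$ gives
$$0\le\lambda_n^R(B)-L^{(n)}(B)=\int(|v|-R)^+\le CR_0e^{-cR/R_0},$$
where now $C,c$ depend only on $d,r$. Let $n\to\infty$. We see that, near $A$, $L$ is the uniform limit of the continuous functions $\lambda^R_\infty$ as $R\to\infty$. ∎

## 7. Proof of Theorem 3

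Constants may now depend on $A,\omega,\gamma$. The map $A\mapsto\wedge^pA$ is locally Lipschitz, and it turns a gap at index $p$ into a gap at index $1$. So we may assume $p=1$ and $\|A\|_r<1$.

By Theorem 2, for small $\delta_0$ both pairs $(B,\omega)$ and $(B',\omega')$ have cocycle norm at most $1$ and top exponent at least some fixed $-R$.

Put $K=(\gamma/(2d\delta))^{1/(\tau+1)}$ and $N=\lfloor K\rfloor$. Since $|k\cdot(\omega-\omega')|\le d|k|\delta$, both frequencies belong to $\mathrm{DC}(\gamma/2,\tau,K)$. Also $(\log K)/K\le CK^{-\beta}$. Thus Theorem 1 applies to both pairs, with
$$\varepsilon_n\le Cn^{-\beta}\qquad(1\le n\le N).\tag{7.1}$$

Iterates of $B'$ are taken over $\omega'$. We use the identity
$$B_n(x)-B_n'(x)=\sum_{j=0}^{n-1}B_{n-1-j}(x+(j+1)\omega)\,\big[B(x+j\omega)-B'(x+j\omega')\big]\,B_j'(x).\tag{7.2}$$
By Cauchy's estimate, each bracket has norm at most $Cn\delta$.

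### Part (a)

Let $L_{\max}\ge L_{\min}$ be the two top exponents. For $n\le N$, Theorem 1(a) and (7.2) give
$$\max\|B_n-B_n'\|\le\delta\exp(nL_{\max}+C_1n^{1-\beta}).$$
Take the largest $n$ with $C_1n^{1-\beta}\le\frac12|\log\delta|$. For small $\delta$ we have $n\le N$, and the right side is at most $\frac12e^{nL_{\max}}$.

The $n$-th iterate of the pair with exponent $L_{\max}$ has norm at least $e^{nL_{\max}}$ somewhere. At that point the other iterate has norm at least $\frac12e^{nL_{\max}}$. Applying Theorem 1(a) to the latter gives
$$L_{\max}-L_{\min}\le Cn^{-\beta}\le C|\log\delta|^{-\beta/(1-\beta)}=C|\log\delta|^{-1/(\tau-1)}.$$

### Part (b)

We use an elementary three-matrix form of the avalanche principle of [GS]. For contractions $X,Y$,
$$\big|\,\|XgY\|\,\|g\|-\|Xg\|\,\|gY\|\,\big|\le3\|\wedge^2g\|.\tag{7.3}$$
Indeed, the left side vanishes when $g$ has rank at most one. Replacing $g$ by its best rank-one approximation changes the two products by at most $\sigma_1\sigma_2$ and $2\sigma_1\sigma_2$, respectively. For scalar matrices we interpret $\wedge^2g$ as $0$.

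By Theorem 2, after decreasing $\delta_0$ there is a fixed $\kappa\in(0,1)$ such that $L(\wedge^2B)\le2L(B)-4\kappa$, and likewise for $(B',\omega')$. The following argument applies to either pair. We write it for $(B,\omega)$, with $L=L(B,\omega)$.

Apply Theorem 1 to $B$, and to $\wedge^2B$ with $2R+4$ in place of $R$. By (7.1), for $n\le N$,
$$\max\|\wedge^2B_n\|\le Ce^{n(2L-3\kappa)},\qquad\operatorname{mes}\{\|B_n\|<e^{n(L-\kappa)}\}\le Ce^{-cn^\beta},\qquad\big\|\log\|B_n\|\big\|_{L^2}\le Cn.\tag{7.4}$$

Put $\alpha_n=\int\log\|B_n\|$. For $2\le n<N$, apply (7.3) with
$$g=B_{n-1}(x+\omega),\qquad X=B(x+n\omega),\qquad Y=B(x).$$
Outside a set of measure $Ce^{-cn^\beta}$, both products in (7.3) are at least $e^{2n(L-\kappa)}$. There their logarithms differ by at most $Ce^{-\kappa n}$. Integrate, using Cauchy–Schwarz and (7.4) on the exceptional set. This gives
$$|\alpha_{n+1}-2\alpha_n+\alpha_{n-1}|\le Ce^{-cn^\beta}.$$
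By summation, each increment $\alpha_{t+1}-\alpha_t$ with $n\le t<N$ is within $Ce^{-cn^\beta}$ of $\alpha_{n+1}-\alpha_n$, after decreasing $c$. Average over $t$, and use $|\alpha_l-lL|\le Cl^{1-\beta}$ for $l=n,N$. For $2\le n\le N/2$, we get
$$|L-(\alpha_{n+1}-\alpha_n)|\le Ce^{-cn^\beta}+CN^{-\beta}.\tag{7.5}$$

Choose $n=\lfloor|\log\delta|/(2R+4)\rfloor$, and let $l\in\{n,n+1\}$. By (7.2), $\|B_l-B_l'\|\le Cn^2\delta$. By (7.4), both $\|B_l\|$ and $\|B'_l\|$ are at least $c\delta^{1/2}$ outside a set of measure $Ce^{-cn^\beta}$. Hence the values of $\alpha_l$ for the two pairs differ by at most
$$Cn^2\delta^{1/2}+Ce^{-cn^\beta}.$$
Since $N^{-\beta}\le C\delta^{\beta/(\tau+1)}$, applying (7.5) to both pairs proves (b). ∎

## 8. Proof of Theorem 4

Let $a\not\equiv0$ be bounded and holomorphic on $\mathbb T^d_r$, and nonnegative on $\mathbb T^d$. For $0\le\delta\le1$, put
$$A^\delta(x)=\begin{pmatrix}a(x)&\delta\\\delta&1\end{pmatrix},\qquad a_n(x)=\prod_{j=0}^{n-1}a(x+j\omega).$$
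For rationally independent $\omega$, the ergodic theorem shows that the exponents of $A^0$ are $\int\log a$ and $0$.

The entries of $A^\delta$ are nonnegative. For $n\ge2$, the $(1,1)$ entry of $A_n^\delta$ is at least $a_n+\delta^2$, as the index paths $1,1,\dots,1$ and $1,2,\dots,2,1$ show. The $(1,1)$ entry is supermultiplicative on nonnegative matrices. Therefore
$$L(A^\delta)\ge\frac1n\int\log(a_n+\delta^2)\qquad(n\ge2).\tag{8.1}$$

### Part (a)

Define $\omega_1$ by requiring its continued fraction denominators to satisfy
$$q_{j+1}=\lceil q_j^{\tau-1}\rceil q_j+q_{j-1}.$$
Then $q_j^\tau\le q_{j+1}\le3q_j^\tau$. The standard best approximation inequalities give $\|q_j\omega_1\|_{\mathbb T}\le q_j^{-\tau}$, and $\|k\omega_1\|_{\mathbb T}\ge\frac16|k|^{-\tau}$ for all integers $k\ne0$.

If $d>1$, consider the set of $(\omega_2,\dots,\omega_d)$ for which $\|k\cdot\omega\|_{\mathbb T}<\gamma|k|^{-\tau}$ for some $k$ with $(k_2,\dots,k_d)\ne0$. Its measure is at most $2\gamma\sum_{k\ne0}|k|^{-\tau}$. Since $\tau>d$, this is less than $1$ for small $\gamma$. So $\omega_1$ extends to some $\omega\in\mathrm{DC}(\gamma,\tau,\infty)$.

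Take $a(x)=4\sin^2\pi x_1$. Then
$$\log a=-\sum_{k\ne0}\frac{e^{2\pi ikx_1}}{|k|}$$
in $L^2$, so $L(A^0)=0$. Let $q=q_j$ be large and $n=\lfloor q^\tau/2\rfloor$. Then $n\|q\omega_1\|_{\mathbb T}\le1/2$. The Fourier coefficient of $\log a_n$ at $(q,0,\dots,0)$ has modulus
$$\frac1q\,\frac{|\sin\pi nq\omega_1|}{|\sin\pi q\omega_1|}\ge\frac{2n}{\pi q}.$$
Since $\log a_n$ has mean zero,
$$L^{(n)}(A^0)=\frac1n\int(\log a_n)^+=\frac1{2n}\|\log a_n\|_{L^1}\ge\frac1{\pi q}\ge cn^{-1/\tau}.$$

Now take $\delta=e^{-n/(4\pi q)}$, so that $|\log\delta|$ is comparable to $q^{\tau-1}$. We have $\log(a_n+\delta^2)\ge(\log a_n)^++2\log\delta$. So (8.1) gives
$$L(A^\delta)\ge\frac1{2\pi q}\ge c|\log\delta|^{-1/(\tau-1)}.$$

### Part (b)

We first construct an analytic function that vanishes at infinitely many points of one orbit. We choose integers $0<n_1<n_2<\cdots$ and real trigonometric polynomials $g_j$ in one variable such that $g_0=0$ and
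$$\|g_j-g_{j-1}\|_r\le2^{-j},\qquad g_j(n_i\omega_1)=\sin(2\pi n_i\omega_2)\quad(i\le j).$$

Given $g_{j-1}$, put $P_j(t)=\prod_{i<j}\sin^2\pi(t-n_i\omega_1)$. Since $|g_{j-1}|<1$, there is $x^*\in\mathbb T^d$ with
$$P_j(x_1^*)\ne0,\qquad\sin2\pi x_2^*=g_{j-1}(x_1^*).$$
By minimality, we can choose $n_j$ larger than its predecessors with $n_j\omega$ as close to $x^*$ as we wish. Then
$$g_j=g_{j-1}+\frac{\sin(2\pi n_j\omega_2)-g_{j-1}(n_j\omega_1)}{P_j(n_j\omega_1)}\,P_j$$
has the required properties.

Let $g=\lim g_j$ and $f(x)=\sin2\pi x_2-g(x_1)$. Then $f\not\equiv0$, and $f(n_j\omega)=0$ for all $j$. Let $a$ be the positive multiple of $f^2$ with $\int\log a=1$. The exponents of $A^0$ are $1$ and $0$.

Since $f$ is Lipschitz, there is $C\ge1$ such that $a\le C$ and $a(x+n_j\omega)\le C|x|^2$ for all $j$ and all $x\in\mathbb T^d$. Fix $p\ge1$ and put $n=n_p+1$. Then $a_n(x)\le C^n|x|^{2p}$. By (8.1),
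$$L(A^\delta)-L(A^0)\ge\frac1n\int\log\Big(1+\frac{\delta^2}{a_n}\Big)\ge\frac{\log2}n\operatorname{mes}\{a_n\le\delta^2\}\ge c_p\,\delta^{d/p}$$
for all $0<\delta\le1$, with $c_p>0$. Choosing $p>d/\alpha$ completes the proof. ∎
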